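# On the Absence of Type I Singularities for Energy Critical Self-Gravitating Wave Maps Without Symmetry

Claude

*Autonomous unpublished manuscript*

## Preface

Vacuum spacetimes with one spacelike translational Killing field are described by Einstein's equations in 2+1 dimensions coupled to a wave map into the hyperbolic plane. It is conjectured that asymptotically flat solutions of this energy critical system never become singular. For arbitrary large data this is known only under an additional rotational symmetry.

Here neither that symmetry nor smallness is assumed. We prove that a singularity cannot form at the rate dictated by scaling. If the first derivatives of the metric and of the map are bounded by $A/|t|$ near a point, with $A$ arbitrary, then the energy does not concentrate there and the solution continues smoothly. This excludes continuously and discretely self-similar naked singularities, as well as every other singularity with that rate. Faster concentration is not excluded, so the full conjecture remains open.

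## Conventions

The signature is $(-++)$. The letters $c,C$ denote positive constants, which may change from line to line. In a chart, $|\cdot|$ is the Euclidean norm of the components of a tensor, or the Lebesgue measure of a set. Spacetime integrals use the volume form of the metric in the integrand. We write $\mathbf{Rm}$, $\mathbf R$, $\mathbf E$ for the Riemann, Ricci and Einstein tensors, and $J^\pm$, $I^\pm$, $D^+$ for the usual causal sets. We pass to subsequences without relabelling.

# 1 Introduction

## 1.1 Preliminaries and Definitions

Let $(N,h)$ be a complete, simply connected Riemannian manifold of nonpositive sectional curvature. We assume that its curvature tensor and each of its covariant derivatives are bounded. A self-gravitating wave map consists of a 2+1 dimensional spacetime $(M,g)$ and a map $U:M\to N$ with

$$\mathbf R_{\mu\nu}=\langle\partial_\mu U,\partial_\nu U\rangle_h,\qquad \nabla^\mu\partial_\mu U=0. \tag{1.1}$$

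The coupling constant has been absorbed into $h$. The first equation says that $\mathbf E=\mathbf T$, where $\mathbf T$ is the energy-momentum tensor of $U$. In three dimensions it makes $\mathbf{Rm}$ a quadratic expression in $dU$.

The 3+1 vacuum equations for $e^{-2\psi}g+e^{2\psi}(dx^3+\mathbf A)^2$ reduce to (1.1) with $U=(\psi,\omega)$, where $\omega$ is the twist potential [18]. The target is then the hyperbolic plane $h=2\,d\psi^2+\frac12e^{-4\psi}d\omega^2$.

### The Cauchy Problem

Smooth data are given on $\Sigma=\mathbb R^2$, with second fundamental form $\mathbf K$. We call them *asymptotically flat* if there is a $\delta>0$ such that $\Sigma$ is exhausted by discs $D_i$ with

$$\oint_{\partial D_i}(k_g-|\mathbf K|)\,ds\ge\delta, \tag{1.2}$$

where $k_g$ is the geodesic curvature. This holds if the metric is asymptotic to a cone of positive angle and $\mathbf K=o(1/r)$. We denote by $(M,g,U)$ the maximal globally hyperbolic development [7].

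### Scaling Symmetry

In a chart, (1.1) is invariant under $(g_{\mu\nu}(z),U(z))\mapsto(g_{\mu\nu}(Tz),U(Tz))$. We call this *rescaling by $T$*. Put

$$K=\{(t,x)\in\mathbb R\times\mathbb R^2:\ t<0,\ |x|\le|t|\}.$$

Let $\Lambda=\{|x|=|t|\}$ be its lateral boundary, $\Sigma_t$ its time slices, and $K_I$ the part with $t\in I$. The origin is the *tip*. The energy

$$E(t)=\int_{\Sigma_t}\mathbf T(\mathbf n,\mathbf n)\,dA,$$

with $\mathbf n$ the future unit normal, is invariant under rescaling.

**Definition 1.1.** A solution on $K_I$ is of *Type I with constant $A$* if

$$|g|+|g^{-1}|\le A,\qquad |\partial g|+|dU|\le \frac{A}{|t|}, \tag{1.3}$$

and if $f=t$ on $K_I$, and $f=t+|x|$ on $\Lambda$, increase to the future and satisfy $g(\nabla f,\nabla f)\le-1/A$. A *Type I cone* in $M$ is a smooth chart onto $K_{[-1,0)}$ in which the solution is of Type I and $\Sigma_{-1}$ is acausal in $M$.

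The condition on $\Lambda$ says that $K$ opens faster than light. Given the other bounds on a larger region, it is arranged by multiplying $x$ by a constant. Acausality is automatic if $t$ extends to a time function on $M$. No gauge condition is imposed.

## 1.2 Background and Overview of Previous Results

Global regularity for asymptotically flat vacuum data with a translational Killing field is conjectured in [2].

**With rotational symmetry.** Berger, Chruściel and Moncrief [4] treated cylindrical spacetimes. For equivariant maps, Gudapati [14] proved non-concentration of energy, and Andersson, Gudapati and Szeftel [2] proved global regularity. For a circularly symmetric scalar field with negative cosmological constant, Cicortas [11] showed that no singularity forms below a threshold mass. Cicortas and Rodnianski [12] constructed locally naked singularities in that model. All these arguments use the area radius and a reduction to 1+1 dimensions.

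**Without rotational symmetry.** The global results of Choquet-Bruhat and Moncrief [8] and of Huneau [15] are perturbative. The classical continuation criterion in wave coordinates requires $\sup_x(|\partial g|+|dU|)$ to be integrable in time. The geometric criteria of Klainerman and Rodnianski [16] and of Wang [21] require a deformation tensor that is bounded, or integrable in time. The rate (1.3) just fails to be integrable.

It is also the natural rate for naked singularities. The examples of Christodoulou [9], and the vacuum examples of Rodnianski and Shlapentokh-Rothman [19], are modelled on self-similar solutions and arise from data of limited regularity.

## 1.3 Overview of Results

The proof has five steps.

1. We replace the mass of the symmetric theory by the rotation number $m(t)$ of parallel transport around $\partial\Sigma_t$. It is monotone, and asymptotic flatness keeps it below $2\pi$. The monotonicity of holonomy in 2+1 gravity goes back to [6] and [17].

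2. If the limiting mass is zero, the rescaled solutions approach a plane wave. Such a wave is incompatible with (1.3) unless it is trivial.

3. If the limiting mass is positive, the rescaled solutions approach a flat conical spacetime outside the past of the tip.

4. In the latter case we prove a Morawetz estimate without any multiplier vector field. The reciprocal of a Lorentzian distance function is a supersolution of the wave equation, and its defect controls the kinetic energy. A convex function on $N$ then controls the remaining energy, which gives a contradiction.

5. Once the energy is small, covariant estimates of high order and Cauchy stability continue the solution past the tip.

Step 4 uses the d'Alembert comparison of Eschenburg [13], whose distributional form is developed in [3], and the semiconvexity of distance functions as in [1]. On Minkowski space the same weight appears in the work of Sterbenz and Tataru [20]. The convex function plays the part of the Grillakis multiplier in [14].

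**Theorem 1.2.** *Let $(M,g,U)$ be the maximal development of smooth asymptotically flat data for (1.1), and let $K_{[-1,0)}\subset M$ be a Type I cone with any constant $A$. Then:*

1. *The energy does not concentrate: $E(t)\to0$ as $t\to0$.*
2. *The tip is not a singularity: $K_{[-1,0)}$ has compact closure in $M$.*

The theorem applies in particular to 3+1 vacuum spacetimes with a translational Killing field, polarized or not.

Suppose the cone is self-similar, meaning that rescaling by some $T<1$ preserves $g$ and changes $U$ by an isometry of $N$. Then it is of Type I and $E$ is periodic in $\log|t|$. Hence it is flat.

Asymptotic flatness enters only through the inequality $m(-1)<2\pi$, and this threshold is sharp. Consider

$$g=-dt^2+9\Big|dx-\frac{x}{2t}\,dt\Big|^2,\qquad U=2^{-1/2}\log|t|,$$

with $U$ running along a geodesic of $N$. This Friedmann solution is of Type I and singular at the tip. Formula (2.3) below shows that it has $m\equiv2\pi$.

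# 2 Mass and the Geometry of Type I Cones

## 2.1 Holonomy, Monotonicity of Mass

Both $M$ and $K_I$ are contractible. Fix an oriented orthonormal frame with $e_0$ future directed, and label the future null directions by $e_0+\cos\beta\,e_1+\sin\beta\,e_2$. Parallel transport around a loop, followed continuously in $\beta$, defines a map $H:\mathbb R\to\mathbb R$ that lifts a Möbius transformation of the circle. The *mass* of the loop is the rotation number

$$m=\lim_{j\to\infty}H^j(\beta)/j.$$

It does not depend on the frame or the base point, and it is continuous and monotone in $H$.

We shall often use the following identity. If $k$ is a vector field along a map $c(\lambda,\sigma)$ and $\nabla_\sigma k=0$, then

$$\nabla_\sigma\nabla_\lambda k=\mathbf{Rm}(\partial_\sigma c,\partial_\lambda c)k. \tag{2.1}$$

**Lemma 2.1.** *Let $c(\lambda,\cdot)$, $0\le\lambda\le1$, be a piecewise smooth family of counterclockwise loops sweeping outwards over a spacelike surface $\mathcal S$ with future unit normal $\mathbf n$. Express their holonomies $H_\lambda$ in a frame that is parallel along the curve of base points. Let $k$ be obtained by transporting the null vector labelled $\beta$ along that curve and then along the loops. Then*

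$$H_1(\beta)-H_0(\beta)=\int_{\mathcal S}\alpha^{-1}\,\mathbf T(\mathbf n,k)\,dA\ \ge0,$$

*where $\alpha(\lambda)>0$ is the $e_0$-component of $k$ at the end of the loop.*

*Proof.* At a point of $\mathcal S$, choose an oriented orthonormal frame $\mathbf n,e_1,e_2$ with $k$ proportional to $\mathbf n+e_1$. In three dimensions,

$$g(\mathbf{Rm}(e_1,e_2)e_1,e_2)=-\mathbf E(\mathbf n,\mathbf n),\qquad g(\mathbf{Rm}(e_1,e_2)\mathbf n,e_2)=-\mathbf E(\mathbf n,e_1).$$

Thus $g(\mathbf{Rm}(e_1,e_2)k,e_2)=-\mathbf T(\mathbf n,k)$. Moreover,

$$\mathbf T(\mathbf n,\mathbf n+e_1)=\tfrac12|dU(\mathbf n+e_1)|^2+\tfrac12|dU(e_2)|^2. \tag{2.2}$$

The unit vector $e_2$ spans $k^\perp/k$, so it is parallel along the loop modulo $k$. At the start of the loop $\nabla_\lambda k=0$, and at the end $g(\nabla_\lambda k,e_2)=\alpha\,\partial_\lambda H_\lambda(\beta)$. Take the product of (2.1) with $e_2$ and integrate in $\sigma$ and $\lambda$. ∎

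Let $m(t)$ be the mass of $\partial\Sigma_t$.

**Lemma 2.2.** *For a Type I solution, $m(t)$ is non-increasing and $0\le m(t)\le CE(t)$. For a Type I cone in an asymptotically flat development, $m(-1)\le2\pi-\delta$.*

*Proof.* The first assertions follow from Lemma 2.1 applied to $\Lambda$ and to $\Sigma_t$.

For the last, use along $\partial D_i$ the frame formed by the normal of $\Sigma$, the outer conormal $e_1$ and the tangent $e_2$. A parallel null direction satisfies

$$\frac{d\beta}{ds}=-k_g\pm\mathbf K(e_2,-\sin\beta\,e_1+\cos\beta\,e_2), \tag{2.3}$$

with the sign fixed by the convention for $\mathbf K$. This frame makes one positive turn relative to a frame on $D_i$. By (1.2), $H(\beta)\le\beta+2\pi-\delta$.

For large $i$, the union of $\Sigma_{-1}$ and a collar of $\partial D_i$ in $\Sigma$ is acausal. Every compact acausal spacelike submanifold with boundary of a globally hyperbolic spacetime lies in a spacelike Cauchy surface [5, Theorem 1.1 and Section 4]. Project that surface to $\Sigma$ along a timelike vector field. This shows that $\partial D_i$ bounds in it a disc containing $\Sigma_{-1}$. Apply Lemma 2.1 to the annulus between the two circles. ∎

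## 2.2 Limit Metrics

A sequence of Type I solutions with a common constant has a subsequence along which $g_n\to g$ locally uniformly, and the Christoffel symbols converge weak-$*$. The limit is Lipschitz and satisfies the conditions on the metric in Definition 1.1. We call it a *limit metric*. Covariant derivatives of Lipschitz fields are understood almost everywhere.

For all these metrics, past directed causal curves cannot leave $K$ through $\Lambda$, and causal curves parametrized by $t$ have bounded coordinate speed. We put $X=\nabla t/g(\nabla t,\nabla t)$ and denote its flow by $\Phi_s$, so that $t\circ\Phi_s=t+s$.

**Lemma 2.3.** *Let $du\ne0$ be a parallel null one-form for a limit metric on $K_I$, and let $\omega(t)$ be the oscillation of $u$ on $\Sigma_t$. Then $\omega(t)$ is comparable to $|t||du|$ at every point of $\Sigma_t$. For $t\le t'$,*

$$u(\Sigma_{t'})\subset u(\Sigma_t),\qquad \omega(t')\le \frac{C\,\omega(t)}{1+\log(t/t')}.$$

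*Proof.* By (1.3), the values of $|du|$ at points with comparable $|t|$ are comparable. The restriction of a null covector to $\Sigma_t$ has size comparable to that of the covector. Following the gradient of $u|_{\Sigma_t}$ from the centre to the boundary gives the first claim.

The function $u$ is constant on the null integral curves of $\nabla u$, and these can be followed to the past within $K$. This gives the inclusion, so $\omega$ is non-increasing.

On an integral curve of $X$ from $\Sigma_t$ to $\Sigma_{t'}$, the function $u$ is monotone and takes values in $u(\Sigma_t)$. It changes by at least $c\,\omega(t')$ each time $|t|$ is halved. The last inequality follows. ∎

**Lemma 2.4.** *Let $W\subset K$ be compact and convex with nonempty interior, and suppose $dU_n\to0$ in $L^2(W)$. Then there are frames $e^n$ on $W$ that converge uniformly to a $g$-orthonormal parallel frame, with $\nabla e^n\to0$ uniformly. In particular, $g$ is flat on $W$, it has $C^{1,1}$ affine coordinates, and its parallel transport is the limit of those of $g_n$.*

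*Proof.* Transport an orthonormal frame from a fixed point $p_0$ to $p$ along the broken coordinate segment $p_0\to q\to p$. Average over $q\in W$. The result equals the given frame at $p_0$, and (2.1) gives

$$|\nabla e^n|(p)\le C\int_W\frac{|\mathbf{Rm}_n(z)|}{|z-p|^2}\,dz\le C\|\mathbf{Rm}_n\|_{L^4(W)}.$$

The right side tends to zero, since $\mathbf{Rm}_n$ is bounded and tends to zero in $L^1$. The frames are uniformly Lipschitz, so a subsequence converges. The limit coframe is closed, and its potentials are the affine coordinates. ∎

**Lemma 2.5.** *Let $g$ be a limit metric on $K$ that is flat near $\Lambda$. Suppose that near $\Lambda$ there are a parallel future unit timelike field $P$ and a field $S$ with $\nabla S=\mathrm{Id}$. Put*

$$\theta=g(S,P),\qquad Y=S+\theta P,\qquad r=g(Y,Y)^{1/2}.$$

*If $\theta,r\to0$ on $\Lambda$ as $t\to0$, then $|\theta|<r$ and $|t|\le Cr$ on $\Lambda$. If also $|P|\le C$ on $\Lambda$, then $|\theta|\le(1-c)r$ there.*

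*Proof.* Let $\bar Y$ be the field tangent to $\Lambda$ whose projection along $P$ is $Y$. Then $dr(\bar Y)=r$ and $g(\bar Y,\bar Y)=r^2-d\theta(\bar Y)^2$. Along the flow of $-\bar Y$, the function $r$ decays like $e^{-s}$.

Since $\Lambda$ is uniformly spacelike, the trajectory from $p$ has coordinate length at most $Cr(p)$, and its length after time $s$ is at most $Cr(p)e^{-s}$. It cannot reach the tip while $r>0$. So it exists for all $s\ge0$ and converges either to the tip or to a zero of $Y$.

A zero of $Y$ is a sink, so its basin is open. The uniform bound on the remaining length shows that the basin is also closed. It would therefore be all of $\Lambda$, and every loop in $\Lambda$ would be contractible, which is false.

Hence every trajectory tends to the tip. The length bound gives $|t|\le Cr$, and integrating $|d\theta|<|dr|$ gives $|\theta|<r$. If $|P|\le C$, then $d\theta(\bar Y)^2\le Cg(\bar Y,\bar Y)$, so $|d\theta|\le(1-c)|dr|$ along trajectories. ∎

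# 3 Non-Concentration of Energy

This chapter proves the following rigidity statement.

**Proposition 3.1.** *Let $(g_n,U_n)$ be smooth solutions on $K_{[-L_n,-1/L_n]}$, where $L_n\to\infty$, of Type I with a common constant. Suppose that $m_n(t)\to m_0<2\pi$ for every $t<0$. Then $m_0=0$ and $dU_n\to0$ in $L^2_{\rm loc}(K)$.*

Let $g$ be a limit metric of the sequence. Section 3.1 treats the case $m_0=0$. Sections 3.2–3.4 show that $m_0>0$ is impossible.

## 3.1 Non-Concentration of Energy with Vanishing Mass

Fix a large $T$. The holonomies of $\partial\Sigma_{-T}$, based at $x=(0,T)$, converge along a subsequence to a map with rotation number zero. This map has a fixed point $\beta$, so $H_n(\beta)-\beta\to0$.

Define a null field $k_n$ by three successive transports of the vector labelled $\beta$:

- along the ray $x=(0,|t|)$ of $\Lambda$;
- counterclockwise along the circles $\partial\Sigma_t$, over the half $x^1\le0$ of $\Lambda$;
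- along the chords of $\Sigma_t$ parallel to the $x^1$-axis.

For $t>-T$, the loop $\partial\Sigma_{-T}$ bounds the union of $\Sigma_t$ and a part of $\Lambda$. Sweep out $\Sigma_t$ by the loops formed by a chord and the arc above it, and sweep out $\Lambda$ by circles. By Lemma 2.1 and (2.2), the restriction of $dU_n$ to $k_n^\perp$ tends to zero in $L^2_{\rm loc}$, both on the half of $\Lambda$ and in $K_{[-T,0)}$. Consequently, in the same sense,

$$\mathbf T_n=\rho_n\,k_n\otimes k_n+o(1),\qquad \mathbf{Rm}_n(\cdot,\cdot)k_n=o(1),$$

with $\rho_n\ge0$ locally bounded.

Apply (2.1) first along the circles and then along the chords. In the interior of $K_{[-T,0)}$, it shows that $\nabla k_n$ is locally bounded and tends to zero in $L^1_{\rm loc}$. So $k_n$ converges to a parallel null field $k=\nabla u$, which extends to the boundary.

Put $W_n=X_n/g_n(X_n,k_n)$. Since $\mathbf T_n$ is divergence free and $g_n(W_n,k_n)=1$,

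$$\operatorname{div}\big(\mathbf T_n(W_n,\cdot)\big)=\rho_n\,g_n(\nabla_{k_n}W_n,k_n)+o(1)=-\rho_n\,g_n(W_n,\nabla_{k_n}k_n)+o(1)\to0.$$

The weak-$*$ limit $\rho$ of $\rho_n$ thus satisfies $\operatorname{div}(\rho k)=0$. As $\operatorname{div}k=0$, the function $\rho$ is invariant under the flow of $k$.

By (1.3) and Lemma 2.3, $\rho\,\omega(t)^2\le C$. Following the flow back to $\Sigma_{-T}$ gives $\rho\le C\omega(-T)^{-2}$ almost everywhere. Every weak limit of $t^2|dU_n|^2$ is therefore bounded by

$$C\,\frac{\omega(t)^2}{\omega(-T)^2}\le\frac{C}{(1+\log(T/|t|))^2}.$$

Letting $T\to\infty$ proves Proposition 3.1 when $m_0=0$.

## 3.2 Non-Concentration of Energy Outside the Past of the Tip

Assume from now on that $0<m_0<2\pi$. Constants may depend on $m_0$ and on the limit metric.

Let $V$ be the set of points of $K$ from which no future directed $g$-causal curve runs to the tip. By the limit curve theorem, $V$ is open in $K$ and $J^+(p)$ is a compact subset of $V$ for each $p\in V$. The set $V$ contains $\Lambda$, and the flow of $X$ retracts it onto $\Lambda$.

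**Lemma 3.2.** *We have $dU_n\to0$ in $L^2_{\rm loc}(V)$. There are $C^{1,1}$ functions $r,\theta$ on $V$ such that locally*

$$g=-d\theta^2+dr^2+r^2d\vartheta^2,$$

*with $P=-\partial_\theta$ future directed. They have the following properties.*

1. *On $V$, $|P|\le C$ and $c|t|\le r\le C|t|$.*
2. *The function $v=r-\theta$ is positive on $V$, and $v\ge cr$ on $\Lambda$.*
3. *Extended by zero, $v$ is continuous on $K$ and non-decreasing along future directed causal curves.*

*Proof.* **The flux through $\Lambda$.** For $t<t'$, the holonomies of $\partial\Sigma_{t'}$ and $\partial\Sigma_t$, expressed as in Lemma 2.1, have limits $H'\le H$. Both have rotation number $m_0\in(0,2\pi)$, so both are elliptic.

Conjugate $H$ to $\beta\mapsto\beta+m_0$. The map $H'$ has an invariant probability measure of full support on the circle, and the mean of $H'(\beta)-\beta$ for this measure is $m_0$. Hence $H'=H$.

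Lemma 2.1, applied to three different directions, now gives $dU_n\to0$ in $L^2_{\rm loc}(\Lambda)$. For $p\in V$, the $g_n$-future of $p$ lies in a fixed compact set when $n$ is large. The energy inequality in this future gives $dU_n\to0$ in $L^2_{\rm loc}(V)$. By Lemma 2.4, $g$ is flat on $V$.

**The fields $P$ and $S$.** The linear holonomy $L$ of $\partial\Sigma_t$ is a rotation by $m_0$. Its axis defines a parallel future unit timelike field $P$ on $V$. We have $|L|\le C$ and

$$L+L^{-1}-2\cos m_0=-2(1-\cos m_0)\,P\otimes g(P,\cdot).$$

So $|P|\le C$ on $\Lambda$.

The translational part of the affine holonomy of $\partial\Sigma_t$ has size $O(|t|)$. Its component along $P$ is a period of the closed form $g(P,\cdot)$. This is independent of $t$, so it vanishes. The affine holonomy therefore has a line of fixed points, which gives a single-valued field $S$ on $V$ with $\nabla S=\mathrm{Id}$.

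Define $\theta,Y,r$ as in Lemma 2.5. Solving for the fixed points gives $r\le C|t|$ on $\Lambda$. Since $|d\theta|\le C$ on $\Lambda$, we may add a multiple of $P$ to $S$ so that $\theta\to0$ at the tip. Lemma 2.5 then gives $|\theta|\le(1-c)r$ and $r\ge c|t|$ on $\Lambda$.

**The function $v$.** Suppose $S(p)$ were causal or zero at some $p\in V$. Then $S$ would remain so along a future directed straight line from $p$ tangent to $S(p)$. This line reaches $\Lambda$, where $S$ is spacelike. Hence $|\theta|<r$ on all of $V$, and the metric has the stated form.

Following $P$ to $\Lambda$ keeps $r$ constant, so $r\le C|t|$ on $V$. The form of the metric shows that $v$ is non-decreasing along future directed causal curves. Thus

$$v(p)\le C\inf_{J^+(p)}|t|.$$

Let $p$ approach a point $p'\notin V$. A causal curve runs from $p'$ to the tip. The curve from $p$ with the same velocity components in a Lipschitz orthonormal frame follows it on any compact interval. So $v(p)\to0$, which proves assertions 2 and 3.

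**The remaining bounds.** From $p\in V\cap\Sigma_t$, move within $\Sigma_t$ in the plane spanned by $P$ and $Y$, with $r$ increasing at unit rate. This curve is spacelike, so $v$ increases and the curve stays in $V$. Since $r\le C|t|$, it reaches $\Lambda$ after length at most $C|t|$. Parallel transport gives $|P(p)|\le C$.

Finally, the integral curve of $P$ from $p$ reaches $\Lambda$ within parameter length $2r$. Hence $|t(p)|\le Cr$. ∎

## 3.3 The Distance Function and a Morawetz Estimate

Choose $a$ and $|t_1|$ so large that $v>4$ at all points of $\Lambda$ where $r\ge a$ or $t\le t_1$. The set

$$Z=\{v=4,\ r=a\}\cup\{v\le1,\ t=t_1\}$$

is compact and lies in the interior of $K$. Choose $t_2\le2\min_Zt$ such that $r\ge2a$ on $V\cap\{t\le t_2\}$, and put $\Omega=\{v<4,\ t<t_2\}$.

Let $\tau_n(p)$ be the maximal $g_n$-length of a future directed causal curve from $p$ to $Z$, and put $w_n=1/\tau_n$. We write $J_n^-$ and $I_n^-$ for pasts with respect to $g_n$, and $\Phi_s$ for the flow of $X_n$.

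**Lemma 3.3.**

1. *Each compact subset of $\Omega$ lies in $I_n^-(Z)$ for large $n$, with $\tau_n$ bounded below on it.*
2. *On $\Omega\cap\{2\le v\le3\}$, $w_n$ converges pointwise to $w=(4-v)^{-1/2}(2r-2a+4-v)^{-1/2}$.*
3. *Let $T\ge|t_2|$ and $p\in K_{[-2T,-T]}$. If $\Phi_s(p)\in J_n^-(Z)$ with $0<s\le cT$, then $\tau_n(p)\ge c\sqrt{sT}$. Consequently, for measurable $\mathcal A\subset J_n^-(Z)\cap K_{[-2T,-T]}$,*

$$\int_{\mathcal A}w_n\le C\sqrt{T|\mathcal A|}\le CT^2. \tag{3.1}$$

*Proof.* Every $p\in\Omega$ is joined to $Z$ by a $g$-causal curve:

- If $v(p)=0$, use a curve running to the tip.
- If $0<v(p)\le1$, use the ingoing null line with $v$ constant.
- If $1<v(p)<4$, use the radial straight segment to $(v,r)=(4,a)$, which is timelike.

By the choice of $a$ and $t_1$, these curves do not meet $\Lambda$ before they meet $Z$.

We now deform curves, as in [10]. Let $\gamma$ be parametrized by $t$ with bounded speed, and let $f$ be decreasing with $0\le f\le c|t|$. Put $\tilde\gamma(t)=\Phi_{-f(t)}\gamma(t)$. The flow preserves $dt$, and $|\mathcal L_{X_n}g_n|\le C/|t|$. Therefore

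$$g_n(\dot{\tilde\gamma},\dot{\tilde\gamma})\le g_n(\dot\gamma,\dot\gamma)+Cf/|t|-c|f'|. \tag{3.2}$$

For assertion 1, take a $g$-causal curve to $Z$ from a point slightly to the future of $p$. Let $f'=-C'f/|t|-\epsilon$, with $f=0$ at the endpoint. For large $C'$, small $\epsilon$ and large $n$, the deformed curve is uniformly $g_n$-timelike. It starts in the timelike future of a fixed neighbourhood of $p$.

For assertion 2, the radial segment has $g$-length $1/w$, so $\liminf\tau_n\ge1/w$. Conversely, maximizing $g_n$-geodesics parametrized by $t$ have bounded acceleration. A subsequence converges in $C^1$ to a $g$-causal curve. On this curve $v\ge2$, so it ends on $\{v=4,r=a\}$. Its length is at most $\int\sqrt{d\theta^2-dr^2}\le1/w$.

For assertion 3, take a $g_n$-causal curve from $\Phi_s(p)$ to $Z$. Let $f$ decrease linearly from $s$ to $0$ on an initial interval of length $c_1T$. For small $c_1$, the right side of (3.2) is at most $-cs/T$ on this interval. This gives the lower bound on $\tau_n(p)$.

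Since $J_n^-(Z)$ is a past set, it follows that each integral curve of $X_n$ meets $\{\tau_n<\sigma\}\cap J_n^-(Z)\cap K_{[-2T,-T]}$ in a set of length at most $C\sigma^2/T$. That set therefore has measure at most $C\sigma^2T$, which implies (3.1). ∎

**Lemma 3.4.** *On $I_n^-(Z)\cap\{t<t_2\}$, the function $\tau_n$ is locally semiconvex. At almost every point $p$ there is a unique maximizing geodesic $\gamma$ to $Z$, and its future unit tangent at $p$ is $\nabla\tau_n$. If $\tau_n(p)\ge\epsilon|t(p)|$, then $|\nabla\tau_n(p)|\le C_\epsilon$. In the sense of distributions,*

$$-\Box w_n\ \ge\ \nu_n:=\tau_n^{-4}\int_0^{\tau_n}s^2\,|dU_n(\dot\gamma(s))|^2\,ds, \tag{3.3}$$

*where $s$ is the distance to $Z$ along $\gamma$.*

*Proof.* We drop the index $n$. Maximizers exist by global hyperbolicity.

Along a geodesic, $\big|\frac{d}{dt}\log|\dot\gamma|\big|\le C/|t|$. Split the maximizer at time $\sigma t(p)$, where $0<\sigma<1$. This gives

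$$\tau(p)\le C|t(p)|\big(\sigma^{-C}|\dot\gamma(p)|^{-1}+\sigma\big).$$

Taking $\sigma$ small in terms of $\epsilon$ bounds $|\dot\gamma(p)|$.

For each $p$ in a small ball, choose $q_p$ at a fixed small distance along a maximizer from $p$. Let $d$ be the local Lorentzian distance. The functions $f_p=\tau(q_p)+d(\cdot,q_p)$ are smooth on the ball, with uniform $C^2$ bounds. They satisfy $f_p\le\tau$, with equality at $p$. So $\tau$ is semiconvex and is the supremum of countably many of them, say $f_j$. Where $\tau$ is differentiable, its gradient is the tangent of every maximizer.

All the $\nabla f_j$ are future unit timelike vectors. Put $f=\kappa^{-1}\log\sum_{j\le J}e^{\kappa f_j}$ and $\lambda_j=e^{\kappa(f_j-f)}$, so that $\sum\lambda_j=1$. Then

$$\Box f=\sum\lambda_j\Box f_j+\kappa\big(-1-g(\nabla f,\nabla f)\big)\ge\sum\lambda_j\Box f_j.$$

The inequality is the reverse triangle inequality for $\nabla f=\sum\lambda_j\nabla f_j$. Letting $\kappa,J\to\infty$ shows that $\Box\tau$ is locally bounded below. Hence the singular part of this measure is nonnegative.

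Its absolutely continuous part is the trace of the pointwise Hessian, which exists almost everywhere by Alexandrov's theorem. At such a point $\nabla^2\tau(\dot\gamma,\cdot)=0$. Let $e_1,e_2$ be parallel orthonormal fields normal to $\gamma$. The second variation of length with the fields $(s/\tau)e_i$ gives

$$\Box\tau=\sum_i\nabla^2\tau(e_i,e_i)\ge-\frac2\tau+\frac1{\tau^2}\int_0^\tau s^2\,\mathbf R(\dot\gamma,\dot\gamma)\,ds.$$

Finally, $\Box(1/\tau)=-\tau^{-2}(\Box\tau+2/\tau)$ and $\mathbf R(\dot\gamma,\dot\gamma)=|dU(\dot\gamma)|^2$. ∎

Let $\zeta=\zeta(v)$ be a cutoff equal to $1$ for $v\le2$ and to $0$ for $v\ge3$. For large $R$, let $\chi=\chi(t)$ be a cutoff equal to $1$ on $[-R,4t_2]$ and supported in $[-2R,2t_2]$, with $|\chi^{(i)}|\le C|t|^{-i}$ for $i\le 2$. Put $\xi=\chi\zeta$.

Fix $p_*\in V$ and put

$$\phi_n=\tfrac12 d_N(U_n,U_n(p_*))^2.$$

By Lemma 3.2 and (1.3), $\phi_n$ and $d\phi_n$ tend to zero locally uniformly on $V$. Every slice meets $V$. So on each compact set, for large $n$,

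$$\phi_n\le C,\qquad |d\phi_n|\le C/|t|,\qquad |\Box\phi_n|\le C|dU_n|^2,$$

with $C$ independent of the set.

**Proposition 3.5 (Morawetz estimate).** *With $C$ independent of $R$,*

$$\limsup_{n\to\infty}\int\xi\,\nu_n\le C,\qquad \limsup_{n\to\infty}\int\xi\,w_n\,\Box\phi_n\le C.$$

*Proof.* By (3.3),

$$\int\xi\nu_n\le-\int w_n\big(\zeta\,\Box\chi+2\,g_n(\nabla\chi,\nabla\zeta)+\chi\,\Box\zeta\big).$$

The function $\Box\chi$ is $O(t^{-2})$ and is supported in two dyadic time intervals. Its contribution is bounded by (3.1).

The other two terms are supported in $\{2\le v\le3\}$. There $w_n\to w$ boundedly, and $\Box_{g_n}\zeta\to\Box_g\zeta$ weak-$*$. In the flat metric of Lemma 3.2,

$$\Box\zeta=\zeta'/r,\qquad g(\nabla w,\nabla\zeta)=\zeta'\,(\partial_r+\partial_\theta)w.$$

After an integration by parts, the limit of these two terms is

$$\int\chi\big(w\,\Box\zeta+2g(\nabla w,\nabla\zeta)\big)=\int\chi\,\zeta'\,w\left(\frac1r-\frac{2}{2r-2a+4-v}\right).$$

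The leading terms cancel, so the integrand is $O(r^{-5/2})$. The covector $dv$ is null and $dv(P)=1$, so $X(v)\ge c$. Hence $\{2\le v\le3\}\cap K_{[-2T,-T]}$ has volume $O(T^2)$. Summing $T^{-1/2}$ over dyadic $T$ proves the first estimate.

For the second, test $\Box w_n\le0$ against $\xi\phi_n\ge0$:

$$\int\xi w_n\Box\phi_n\le-\int w_n\big(2g_n(\nabla\xi,\nabla\phi_n)+\phi_n\Box\xi\big).$$

The terms containing a derivative of $\zeta$ are supported in a compact subset of $V$ and tend to zero. The others are bounded by (3.1). ∎

## 3.4 Non-Concentration of Energy with Nonpositive Curvature

**Choice of a scale.** Let $B_j=K_{[-2^{j+1},-2^j]}$. We may assume that for all large $j$ the limits

$$a_j=\lim_n\int_{B_j}\zeta\nu_n,\qquad b_j=\lim_n\int_{B_j}\zeta w_n\Box\phi_n$$

exist. By (3.1), the regions where $0<\chi<1$ contribute a bounded amount to the second integral in Proposition 3.5. Hence $\sum a_j<\infty$, and the partial sums of the $b_j$ are bounded above. So there are $j_i\to\infty$ with $\limsup b_{j_i}\le0$.

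Choose $n_i$ large enough and rescale by $2^{j_i}$. The integrals above are invariant under rescaling. Suppressing the index $i$, and writing $B=K_{[-2,-1]}$, we obtain a sequence with

$$\int_{K_{[-4,-1/2]}}\zeta\nu\to0,\qquad \limsup\int_B\zeta w\Box\phi\le0,\qquad \int_{B\cap V}|dU|^2\to0. \tag{3.4}$$

We can also arrange that $\{v\le3\}\cap K_{[-4,-1/2]}\subset I^-(Z)$, and that the masses of the slices of $B$ tend to $m_0$.

Let $\mathcal G_\epsilon$ be the set of points of $B$ whose coordinate ball of radius $\epsilon$ lies in $K\setminus V$. Since $K\setminus V$ is a past set,

$$|B\setminus(V\cup\mathcal G_\epsilon)|\le C\epsilon. \tag{3.5}$$

Within distance $\epsilon/2$ of $\mathcal G_\epsilon$, Lemmas 3.3 and 3.4 give $\zeta=1$, $c_\epsilon\le\tau\le C$ and $|\nabla\tau|\le C_\epsilon$.

**The kinetic energy.** Put $\mathbf e_{\rm kin}=|dU(\nabla\tau)|^2$. We claim that

$$\int_{\mathcal G_\epsilon}\mathbf e_{\rm kin}\to0\quad\text{for each }\epsilon>0. \tag{3.6}$$

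Let $\mathcal B$ be a ball of radius $\epsilon/4$ centred in $\mathcal G_\epsilon$, and put $\Psi_s(p)=\exp_p(s\nabla\tau)$. For small $s>0$, this map is defined and differentiable almost everywhere on $\mathcal B$. It is injective, because two maximizers cannot meet at an angle at an interior point.

The differential of $\Psi_s$ preserves $\dot\gamma$. On $\dot\gamma^\perp$ it is given by the Jacobi fields with initial derivative $\nabla^2\tau$. In a parallel frame it therefore equals

$$\mathsf S(\mathsf S^{-1}\mathsf C+\nabla^2\tau),$$

where $\mathsf C=1+O(s^2)$ and $\mathsf S=s(1+O(s^2))$ are the fundamental Jacobi matrices, and $\mathsf S^{-1}\mathsf C$ is symmetric. The second variation on a short segment gives $\nabla^2\tau\ge-C_\epsilon$ on $\dot\gamma^\perp$. So the Jacobian of $\Psi_s$ is at least $1-C_\epsilon s$.

Fix a small $\eta>0$. By the definition of $\nu$,

$$\int_0^\eta\int_{\mathcal B}\mathbf e_{\rm kin}\circ\Psi_s\,ds\le C_\epsilon\int_{\mathcal B}\nu\to0.$$

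Hence there is an $s\in(0,\eta)$, depending on $i$, such that $\mathbf e_{\rm kin}\circ\Psi_s\le\eta$ outside a subset of $\mathcal B$ of measure $o(1)$. By the area formula, the image of the remaining set has volume at least $\operatorname{vol}\mathcal B-C_\epsilon\eta-o(1)$. This image lies within distance $C_\epsilon\eta$ of $\mathcal B$.

Thus $\mathbf e_{\rm kin}\le\eta$ on $\mathcal B$ outside a set of measure $C_\epsilon\eta+o(1)$. Since $\mathbf e_{\rm kin}\le C_\epsilon$ and $\eta$ is arbitrary, a finite covering by such balls proves (3.6).

**The potential energy.** As $N$ has nonpositive, bounded curvature, the Hessian of $\frac12d_N^2$ lies between $h$ and $Ch$ on balls of bounded radius. Complete $\nabla\tau$ to an orthonormal frame by $e_1,e_2$. The wave map equation gives

$$\Box\phi\ge|dU(e_1)|^2+|dU(e_2)|^2-C\,\mathbf e_{\rm kin}. \tag{3.7}$$

By (3.1), (3.4) and (3.5), the integral of $\zeta w|\Box\phi|$ over $B\setminus\mathcal G_\epsilon$ is at most $C\sqrt\epsilon+o(1)$. Together with (3.6) and (3.7), this shows that the negative part of $\zeta w\Box\phi$ tends to zero in $L^1(B)$. By (3.4), so does the positive part.

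Using (3.6) and (3.7) once more gives $\int_{\mathcal G_\epsilon}|dU|^2\to0$ for each $\epsilon$. By (3.4) and (3.5), $dU\to0$ in $L^2(B)$. Some slice of $B$ then has energy tending to zero, and Lemma 2.2 gives $m_0=0$. This contradiction completes the proof of Proposition 3.1. ∎

*Proof of Theorem 1.2, part 1.* By Lemma 2.2, $m(t)$ has a limit $m_0\le2\pi-\delta$ as $t\to0$. So the rescalings by any sequence $T_n\to0$ satisfy the hypotheses of Proposition 3.1. Hence

$$T^{-1}\int_{K_{[-2T,-T]}}|dU|^2\to0\quad\text{as }T\to0.$$

The energy inequality, with (1.3) and the spacelike boundary $\Lambda$, bounds $E(-T)$ by a constant times this quantity. ∎

The result is uniform. In particular, it excludes a long transient self-similar phase of the kind seen in critical collapse.

**Corollary 3.6.** *For all $A,\delta,\epsilon>0$ there is an $L$ with the following property. Every solution on $K_{[-1,-1/L]}$ of Type I with constant $A$ and with $m(-1)\le2\pi-\delta$ has $E(t)<\epsilon$ for some $t$.*

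*Proof.* Otherwise, take counterexamples with $L\to\infty$. Since $m$ is monotone and bounded, there are intervals of diverging length in $\log|t|$ on which the variation of $m$ tends to zero. Rescale at their midpoints and apply Proposition 3.1. ∎

# 4 Regularity at the Tip

Small energy is not known to imply regularity for (1.1) in general. We show that it does so in a Type I cone.

## 4.1 Higher Energies

Put $F=dU$, and let $\nabla$ act also on $U^*TN$.

**Proposition 4.1.** *In the setting of Theorem 1.2, for every $i\ge0$,*

$$|t|^{i+1}\sup_{\Sigma_t}|\nabla^iF|\to0\quad\text{as }t\to0.$$

*Proof.* We shall choose $R$ large, then $j$ large, and then let $T\to0$. Rescale by $T$ and work on the convex set $W=K_{[-1,-1/R]}$. Put $G=\nabla^jF$.

**The equation for $G$.** Commute derivatives in (1.1), and use that $\mathbf{Rm}$ is quadratic in $F$. This expresses $\Box G$ as a sum of products

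$$\nabla^{j_1}F*\cdots*\nabla^{j_l}F,\qquad l\ge3,\quad \sum(j_a+1)=j+3,$$

with bounded coefficients.

Write $\|F\|_{H^j}=\sum_{i\le j}\|\nabla^iF\|_{L^2(W)}$. The covariant Gagliardo–Nirenberg inequalities

$$\|\nabla^iF\|_{L^{2j/i}}\le C\|F\|_{L^\infty}^{1-i/j}\|F\|_{H^j}^{i/j},\qquad \|F\|_{H^j}\le\epsilon\|\nabla G\|_{L^2}+C_\epsilon\|F\|_{L^2}$$

hold on $W$ with constants independent of $T$. Indeed, their usual proof reduces to the inequality between a function and its first two derivatives on coordinate segments. Along a segment, parallel transport trivializes the bundles with bounded distortion, and the covariant acceleration of the segment is bounded, both by (1.3). With Hölder's inequality we obtain

$$\|\Box G\|_{L^2}+\|G\|_{L^2}\le\epsilon\|\nabla G\|_{L^2}+C_\epsilon\|F\|_{L^2}. \tag{4.1}$$

**The energy estimate.** By Chapter 3, $\|F\|_{L^2(W)}\to0$ as $T\to0$. Along any sequence $T\to0$, Lemma 2.4 provides almost parallel frames, which we choose with bounded components on $\Sigma_{-1}$. Let $e_0$ be the normalized timelike member, so that $\nabla e_0\to0$ uniformly on $W$.

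Measure tensors with $h$ and the Riemannian metric $g+2e_0\otimes e_0$, and denote the resulting norm by $|\cdot|_e$. The current

$$J_\mu=\Big(\langle\nabla_\mu G,\nabla_\nu G\rangle_e-\tfrac12g_{\mu\nu}\langle\nabla^\lambda G,\nabla_\lambda G\rangle_e\Big)e_0^\nu$$

is causal, and

$$|\operatorname{div}J|\le C\big(|\nabla e_0||\nabla G|^2+(|\Box G|+|G|)|\nabla G|\big).$$

Its flux through $\Lambda$ has the favourable sign. Its flux through $\Sigma_t$ is comparable to $\int_{\Sigma_t}|\nabla G|_e^2$, with constants that depend on $R$ but not on $j$. By (4.1), the bulk terms involving only $\nabla G$ can be absorbed when $T$ is small. Thus

$$\sup_{-1\le t\le-1/R}\int_{\Sigma_t}|\nabla G|_e^2\le C_R\int_{\Sigma_{-1}}|\nabla G|_e^2+o(1), \tag{4.2}$$

with $C_R$ independent of $j$.

**Change of scale.** The parallel frame may be strongly boosted relative to the coordinates on $\Sigma_{-1/R}$. Lemma 2.3, applied to the null forms $e^0\pm e^a$ of the limit coframe, bounds the components of that coframe by $CR/\log R$. Here $C$ depends only on $A$. The tensor $\nabla G$ has $j+2$ indices, so

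$$|\nabla G|_e\le C^{j+2}|\nabla G|\ \text{ on }\Sigma_{-1},\qquad |\nabla G|\le\Big(\frac{CR}{\log R}\Big)^{j+2}|\nabla G|_e\ \text{ on }\Sigma_{-1/R}.$$

In the original coordinates, define the scale-invariant energy

$$\mathcal E(T)=T^{2j+2}\int_{\Sigma_{-T}}|\nabla^{j+1}F|^2\,dx.$$

Then (4.2) gives

$$\mathcal E(T/R)\le C_R\Big(\frac{C}{\log R}\Big)^{2j+4}\mathcal E(T)+o(1).$$

Fix $R$ with $C/\log R\le\frac12$. For every sufficiently large $j$, the coefficient of $\mathcal E(T)$ is at most $\frac12$. Iterating, and using (4.2) at the intermediate times, gives $\mathcal E(T)\to0$.

Interpolation and the Sobolev inequality, applied to the functions $|\nabla^iF|$, finish the proof. ∎

## 4.2 Continuation

*Proof of Theorem 1.2, part 2.* Rescale by a sequence $T_n\to0$. By Lemma 2.4, the limit metric is flat on $K$. So there is a local isometry $y=(y^0,\vec y)$ from $K$ to Minkowski space.

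Lemma 2.3, applied to three independent null linear functions of $y$, shows that $y$ has a limit at the tip. We take this limit to be $0$. By Lemma 2.5, every point of $y(\Lambda)$ is spacelike separated from $0$.

**A flat disc below the tip.** Some integral curve of $X$ runs to the tip; it is a limit of the curves traced backwards from the points $(t,0)$. Choose $p_0$ on it with $t(p_0)>-1$ and $y^0(p_0)=-b$. Take $b$ so small that no curve from $\{t\ge-1\}$ to $\{t\le-2\}$ has an image of Euclidean length at most $10b$.

The disc $\{y^0=-b,\ |\vec y|\le b\}$ contains $y(p_0)$ and avoids both $0$ and $y(\Lambda)$. Lifting the segments from $y(p_0)$ therefore lifts this disc to the interior of $K$. For some $0<\eta\le\frac1{10}$, the lift extends to a convex neighbourhood of the disc of radius $(1+4\eta)b$. Call the lifted neighbourhood $\mathcal O$. Choose $t'$ later than $\mathcal O$, with $|y|\le\eta b/10$ on $\Sigma_{t'}$.

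Let $y_n$ be $g_n$-normal coordinates at $p_0$, with $y_n(p_0)=y(p_0)$ and with axes converging to those of $y$. By Lemma 2.4 and the Jacobi equation, $y_n\to y$ in $C^1$ on $\mathcal O$, after shrinking $\mathcal O$ slightly. By Proposition 4.1, in these coordinates $g_n$ tends to the Minkowski metric in $C^5$. Likewise $U_n$ tends to zero in $C^5$, in normal coordinates at $U_n(p_0)$.

Using a cutoff, extend $y_n$ to $K_{[-2,t']}$ so that $y_n\to y$ in $C^1$. Fix $n$ large, and put

$$B(\varrho)=\{y_n^0=-b,\ |\vec y_n|\le\varrho b\}\cap\mathcal O.$$

Past directed causal curves leave the original cone only through its acausal initial slice. So causal curves of $M$ between points of the cone stay in the cone. Since $y_n^0$ is a time function on $K_{[-2,t']}$, the disc $B(1+3\eta)$ is acausal in $M$.

**The tip lies in its domain of dependence.** Every past inextendible causal curve from $\Sigma_{t'}$ reaches $\{y_n^0=-b\}$ before $t=-2$, at a point where $|\vec y_n|\le(1+\eta)b$.

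The set of these arrival points is connected, because the flow of $-X_n$ retracts the connected set $J^-(\Sigma_{t'})\cap K_{[-2,t']}\cap\{y_n^0\ge-b\}$ onto it. It contains $p_0$, so it lies in $B(1+\eta)$. Hence

$$K_{[t',0)}\subset D^+(\Sigma_{t'})\subset D^+(B(1+\eta)).$$

**Cauchy stability.** The data on $B(1+3\eta)$ are as close to trivial data as we please. Cut them off outside this disc, and solve the reduced equations in wave coordinates. By classical local existence for small data in $H^4\times H^3$, there is a smooth solution for a time $2b$, with metric close to the Minkowski metric.

In the domain of dependence of the interior of $B(1+3\eta)$, this solution satisfies (1.1). By [5], the disc lies in a spacelike Cauchy surface of $M$. By maximality [7], this domain of dependence embeds isometrically in $M$.

Since the metric is nearly Minkowskian, $D^+(B(1+\eta))$ is contained in a compact subset of that domain. So $K_{[t',0)}$, and with it the whole cone, has compact closure in $M$. ∎

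# 5 Outlook

By Theorem 1.2, a counterexample to the global regularity conjecture would have to concentrate faster than scaling. In every conical chart with a uniformly nondegenerate metric, as in Definition 1.1, it would satisfy

$$\limsup_{t\to0}\ |t|\sup_{\Sigma_t}\big(|\partial g|+|dU|\big)=\infty.$$

Two questions are left open.

**Open Problem 1.** Exclude such faster concentration. The monotonicity of mass and inequality (3.3) do not depend on the Type I bound. The main obstacle appears to be high-frequency energy concentrating along the past light cone of the singular point. On Minkowski space this is ruled out by the theory of energy-dispersed wave maps used in [20], for which we know no self-gravitating analogue.

**Open Problem 2.** Extend Theorem 1.2 to arbitrary compact targets. The sign of the curvature of $N$ was used only for the function $\phi$. Without it, one needs a Liouville theorem for the harmonic maps that remain once the kinetic energy has vanished.
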